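# Directed polymers on diamond lattices with bond disorder: absence of a critical fixed point, critical moments and an essential singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the nature of the phase transition of the directed polymer with bond disorder on the diamond lattice of Derrida and Griffiths, for every branching number $b\ge3$. This transition was predicted to be governed by a non-degenerate, heavy-tailed fixed point of the exact renormalization map, and to have power-law critical behaviour. We show that both predictions fail.

The map has no non-constant fixed point. From every initial law of mean one, its iterates converge either to $1$ or, doubly exponentially fast, to $0$. At the critical point $\beta_c$ the normalized partition function $W_n$ converges to $1$. With $p_*=1+\log2/\log b$, it satisfies $\mathbb E[W_n^{p_*}]-1\asymp1/n$, while all higher moments diverge. Finally, the free energy has an essential singularity: $|f(\beta_c+u)|=\exp(-u^{-1/2+o(1)})$ as $u\downarrow0$.

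## 1. Introduction

This article concerns the distributional recursion
$$
W_{n+1}\overset{d}{=}\frac1b\sum_{i=1}^bW_n^{(i,1)}W_n^{(i,2)},\qquad W_0\ge0,\quad\mathbb E[W_0]=1,\tag{1.1}
$$
where the $W_n^{(i,j)}$ are independent copies of $W_n$. It is the exact renormalization map for the normalized partition function of the directed polymer on a diamond lattice, a model introduced by Derrida and Griffiths [DG89] and Cook and Derrida [CD89]. For $b\ge3$ the model has a phase transition at an inverse temperature $\beta_c$, as does the polymer on $\mathbb Z^d$ for $d\ge3$. The integer moments satisfy closed recursions [CD89], and these give an explicit lower bound $\beta_2$ for $\beta_c$. They leave three questions open:

- Does (1.1) have a non-degenerate fixed point, or any other limiting behaviour between weak and strong disorder?
- What happens to $W_n$ at $\beta_c$, and is $\beta_c>\beta_2$?
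- How does the free energy vanish at $\beta_c$?

The usual renormalization picture attributes the transition to an unstable fixed point at finite disorder. Monthus and Garel [MG08, Sec. IV] developed this picture for (1.1) and supported it by simulations. They predicted a critical fixed law with tail exponent in $(1,2)$, the inequality $\beta_c>\beta_2$, and a finite correlation length exponent.

We answer the three questions for every integer $b\ge3$. Theorem 2.1 shows that the predicted fixed point does not exist, and that $0$ and $1$ are the only possible limits of (1.1). Theorem 2.2 shows that the critical orbit converges to $1$, identifies its critical moment, and confirms that $\beta_c>\beta_2$. Theorem 2.3 shows that the transition is of infinite order, with the exponent $1/2$ of a Berezinskii–Kosterlitz–Thouless transition.

We recall what is known for related models. Lacoin and Moreno [LM10] studied diamond lattices with site disorder and determined when a weak disorder phase exists. For diamond lattices without such a phase, high-temperature scaling limits were obtained in [ACK17, C21]. On $\mathbb Z^d$, $d\ge3$, Junk and Lacoin proved that weak disorder holds at $\beta_c$ [JL24]. They recently bounded $|f(\beta_c+u)|$ above by $\exp(-u^{-1/3+o(1)})$ and, for Gaussian disorder, below by $\exp(-u^{-1+o(1)})$ [JL26]. For hierarchical pinning, an infinite-order transition was predicted in [TC01, DR14]. The exponent $1/2$ was proved in [CDDHLS21] for the integer-valued toy model of Derrida and Retaux. That model has an exact criticality criterion [CEGM84], and no such criterion is known for (1.1).

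### 1.1 The model and notation

Fix an integer $b\ge3$. The diamond graph of generation $0$ is a single edge. Generation $n+1$ is obtained by replacing each edge by $b$ parallel branches of two edges each. Generation $n$ has $(2b)^n$ edges, and each directed path across it has $2^n$ edges. Put independent copies of $W_0$ on the edges, and let $W_n$ be the average over directed paths of the product of the weights along the path. Then (1.1) holds, and we call $(W_n)$ an *orbit*.

Let $\omega$ be a non-constant random variable with $\lambda(\beta)=\log\mathbb E[e^{\beta\omega}]<\infty$ for all $\beta\in\mathbb R$. The polymer at inverse temperature $\beta\ge0$ is the orbit started from $W_0(\beta)=e^{\beta\omega-\lambda(\beta)}$. By concavity of the logarithm, $2^{-n}\mathbb E[\log W_n]$ is non-decreasing. We set
$$
f(\beta)=\sup_n2^{-n}\mathbb E[\log W_n(\beta)]\le0,\qquad\beta_c=\sup\{\beta:f(\beta)=0\},\tag{1.2}
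$$
and $\beta_2=\sup\{\beta:\mathbb E[W_0(\beta)^2]\le b-1\}$.

Throughout, we write
$$
p_*=1+\frac{\log2}{\log b}\in(1,2),\qquad X_n=\log_bW_n,\qquad\varepsilon_n=\mathbb E[W_n^{p_*}]-1\in[0,\infty].
$$
The size-biased law is defined by $\mathbb E^*[F(W_n)]=\mathbb E[W_nF(W_n)]$. Thus $\mathbb E^*[2^{X_n}]=1+\varepsilon_n$.

We write $W\preceq\overline W$ for the convex order. The right side of (1.1) is affine in each input, so $W_0\preceq\overline W_0$ implies $W_n\preceq\overline W_n$ for all $n$. The letters $c,C$ denote positive constants that may change from line to line. Unless stated otherwise, they depend only on $b$ and, for the polymer, on the law of $\omega$.

## 2. Main results

### 2.1 Limits and fixed points

The first theorem makes no assumption on the initial law beyond (1.1).

**Theorem 2.1.** *Fix $b\ge3$.*

- *(Dichotomy) Every orbit satisfies exactly one of the following.*

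  **(W)** *$\mathbb E|W_n-1|^{p_*}\to0$, and $\mathbb E[W_n^{p_*}]\le2$ for all $n\ge0$.*

  **(S)** *$\mathbb E[\sqrt{W_n}]\le Ce^{-c2^n}$ for all $n$, with constants depending on the orbit.*

- *(Fixed points) Let $\kappa>0$. Suppose that $Z$ takes values in $[0,\infty)$ and $Z\overset d=\kappa\sum_{i=1}^bZ^{(i,1)}Z^{(i,2)}$, with independent copies on the right. Then $Z=0$ almost surely or $Z=1/(\kappa b)$ almost surely.*

The equation in the second item is the stationary form of [MG08, Eq. (77)]. The first item also excludes non-trivial periodic orbits.

### 2.2 The critical point

**Theorem 2.2.** *Assume $\beta_c<\infty$. Then (W) holds for $\beta\le\beta_c$ and (S) holds for $\beta>\beta_c$. At $\beta=\beta_c$,*
$$
\frac cn\le\mathbb E[W_n^{p_*}]-1\le\frac Cn\quad(n\ge1),\qquad\lim_{n\to\infty}\mathbb E[W_n^p]=\infty\quad(p>p_*).
$$
*In particular $\beta_c>\beta_2$.*

*Remark.* As $\beta\to\infty$, $\mathbb E[W_0(\beta)^{p_*}]$ tends to $\mathbb P(\omega=\operatorname{ess\,sup}\omega)^{1-p_*}$. The moment bound in (W) therefore gives $\beta_c<\infty$ whenever this probability is less than $1/b$. This covers every atomless law.

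### 2.3 The free energy

**Theorem 2.3.** *Assume $\beta_c<\infty$. For all small $u>0$,*
$$
\exp\big(-Cu^{-1/2}|\log u|^{7}\big)\le|f(\beta_c+u)|\le\exp\big(-cu^{-1/2}|\log u|^{-2}\big).
$$

We have not optimized the logarithmic factors. We make no claim for lattices with more than two edges per branch.

### 2.4 Ideas of the proofs and relation to earlier work

*Step 1 (Improving moments).* The rescaled moments $U_n(p)=b^{1-p}\mathbb E[W_n^p]$ satisfy $U_{n+1}=U_n^2+R_n$, where $R_n$ is controlled by lower moments. As long as $U_n(p)$ stays above $1/2$, the recursion is expanding and can be solved backwards in time, analytically in $p$. This raises the order of the bounded moments. For an orbit that stays away from both $0$ and $1$, a concavity inequality lets the procedure run up to $p=3$, where the exact moment recursions give a contradiction. The principle that weak disorder implies bounded moments of some order $p>1$ was established on $\mathbb Z^d$ by Junk [J22], using stopping times.

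*Step 2 (Orbits close to $1$).* We must also exclude orbits that come close to $1$ and then leave. We use a combination of derivatives of $U_n$ that is multiplied by approximately $1+\varepsilon_n$ at each step. It is modelled on a functional used for the Derrida–Retaux recursion in [CDHLS19, CDDHLS21], where the analogue of the estimate $\prod_{k<n}(1+\varepsilon_k)\asymp n^2$ also appears. An inequality, $|a_n|\le C\varepsilon_n$ below, takes the place of the exact criterion of [CEGM84].

*Step 3 (Free energy).* A perturbation of size $u$ of the critical orbit is amplified by about $n^2$ in $n$ generations. This yields the scale $u^{-1/2}$. For the lower bound on $|f|$ we linearize in the convex order and construct a subsolution of the linearized equation. We then compare the size-biased polymer with the Derrida–Retaux recursion. Size-biasing, fractional moments and change of measure are standard tools here; see [B04, LM10].

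The only external result we use, apart from textbook facts, is Landau's theorem [W41, Ch. II, §5], in the following form. *If $Z\ge0$ and $p_1=\sup\{p:\mathbb E[Z^p]<\infty\}\in(0,\infty)$, then $p\mapsto\mathbb E[Z^p]$ has no analytic continuation to a neighbourhood of $p_1$.*

**Organization of the article.** Theorems 2.1, 2.2 and 2.3 are proved in Sections 3, 4 and 5, respectively.

## 3. Proof of Theorem 2.1

### 3.1 The moment recursion

Let $V_i=W_n^{(i,1)}W_n^{(i,2)}$. For $\operatorname{Re}z>0$ and $w\in[0,\infty)^b$, put
$$
H_z(w)=\Big(\sum_iw_i\Big)^z-\sum_iw_i^z,\qquad U_n(z)=b^{1-z}\mathbb E[W_n^z],\qquad R_n(z)=b^{1-2z}\mathbb E[H_z(V_1,\dots,V_b)].
$$
Whenever $\mathbb E[W_n^p]<\infty$, the recursion (1.1) gives
$$
U_{n+1}(p)=U_n(p)^2+R_n(p).\tag{3.1}
$$
We have $R_n(p)\le0$ for $p\le1$ and $R_n(p)\ge0$ for $p\ge1$. For $p\in[1,2]$ the function $H_p$ is concave in each variable, and $H_2$ is affine in each variable. By Jensen's inequality,
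$$
R_n(p)\le x(1-x),\qquad x:=b^{1-p},\quad1\le p\le2,\tag{3.2}
$$
with equality at $p=2$.

**Lemma 3.1.** *If $p>0$ and $\mathbb E[W_n^p]\le A$, then $R_n$ is analytic in $\{0<\operatorname{Re}z<p+(p\wedge1)\}$. On compact subsets it is bounded in terms of $A$, $p$ and $b$ only. This does not require $\mathbb E[W_n]=1$.*

*Proof.* Let $r=\operatorname{Re}z$ and $\alpha=1\wedge(r/2)$, and order the variables so that $w_1\ge w_2\ge\cdots$. By the mean value inequality, locally uniformly in $z$,
$$
|H_z(w)|\le C(w_1^{r-1}w_2+w_2^r)\le C\sum_{i\ne j}w_i^{r-\alpha}w_j^{\alpha}.\tag{3.3}
$$
In the stated strip, $\alpha\le r-\alpha<p$. The claim follows by independence and dominated convergence. ∎

Near $p_*$ we use the parameter $y\in[0,1/4]$ defined by $x=b^{1-p}=\frac12+y$. Thus $y=0$ corresponds to $p=p_*$, and $p$ ranges over a compact subset of $(1,2)$. Set
$$
\sigma_n(y)=x(1-x)-R_n(p)\ge0,\qquad\chi(w)=|w-1|\wedge|w-1|^2.
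$$

**Lemma 3.2.** *There is $C_0=C_0(b)$ such that $|\sigma_n'|\le C_0\sigma_n$ and $|\sigma_n'''|\le C_0$ on $[0,1/4]$, for every orbit.*

*Proof.* Write $\mathbf1=(1,\dots,1)$. Then $\sigma_n=b^{1-2p}(H_p(\mathbf1)-\mathbb E[H_p(V)])$. By concavity, $\mathbb E[H_p(V)]\le\mathbb E[H_p(V_1,1,\dots,1)]$. The concave function $H_p(\cdot,1,\dots,1)$ has second derivative at most $-c$ on $[\frac12,\frac32]$. Hence $\sigma_n\ge c\,\mathbb E[\chi(V_1)]$.

Conversely, for $z$ in a compact subset of $\{1<\operatorname{Re}z<2\}$,
$$
|H_z(w)-H_z(\mathbf1)-\nabla H_z(\mathbf1)\cdot(w-\mathbf1)|\le C\sum_i\chi(w_i)+C\sum_{i\ne j}\chi(w_i)\chi(w_j).
$$
On $[\frac12,\frac32]^b$ this is Taylor's formula. Elsewhere it follows from (3.3), from $\sum_i\chi(w_i)\ge\frac14$, and from $w_i\le2+\chi(w_i)$. Since $\mathbb E[\chi(V_1)]\le2$, the analytic extension of $\sigma_n$ is bounded by $C\,\mathbb E[\chi(V_1)]$ on such compact sets. Cauchy's estimates give both claims. ∎

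### 3.2 Improvement of moments

**Proposition 3.3.** *Let $P>1$, and suppose that $\inf_nU_n(p)>\frac12$ for every $p\in(0,P)$, the value $+\infty$ being allowed. Then $U_n(p)\le1$ for all $n$ and all $p\in[1,P]$.*

*Proof.* Let $p_1=\sup\{p\in[1,P]:\sup_nU_n(p)<\infty\}$. For $p\ge1$ we have $U_{n+1}\ge U_n^2$, so a bounded sequence $(U_n(p))_n$ is bounded by $1$. By Fatou's lemma, $U_n(p)\le1$ on all of $[1,p_1]$. Suppose that $p_1<P$, and put $\kappa=\inf_nU_n(p_1)>\frac12$.

Let $\mathcal B$ be the closed ball of radius $\delta$ around $(U_n(p_1))_n$ in the complex space $\ell^\infty$. Choose $\delta<\kappa-\frac12$ so small that $\kappa^2-2\delta>\frac14$. Using the principal square root, define
$$
\Phi_z(\zeta)_n=\sqrt{\zeta_{n+1}-R_n(z)},\qquad\zeta\in\mathcal B.
$$
By Lemma 3.1, the functions $R_n$ are analytic and uniformly Lipschitz near $p_1$. So for $z$ in a small disc around $p_1$, the radicand lies within $2\delta$ of $U_n(p_1)^2$. Hence $\Phi_z$ has Lipschitz constant at most $(2\sqrt{\kappa^2-2\delta})^{-1}<1$. The map $\Phi_{p_1}$ fixes the centre of $\mathcal B$. After shrinking the disc, $\Phi_z$ therefore maps $\mathcal B$ into itself. Its fixed point $\zeta(z)$ is a uniform limit of iterates, so its coordinates are analytic in the disc.

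For real $p<p_1$ in the disc, the sequence $d_n=\zeta_n(p)-U_n(p)$ is bounded, and
$$
d_{n+1}=(\zeta_n(p)+U_n(p))\,d_n,\qquad|\zeta_n(p)+U_n(p)|\ge\kappa-\delta+\tfrac12>1.
$$
Hence $d_n=0$ for all $n$. By Landau's theorem, $U_n(p)$ is finite, and so equals $\zeta_n(p)$, at every real $p$ in the disc. Since $\zeta(p)$ is bounded, this contradicts the definition of $p_1$. ∎

Call an orbit *persistent* if $U_n(p)\ge1$ for all $n$ and all $p\in(0,1)$.

If an orbit is not persistent, then $U_{n+1}\le U_n^2$ shows that some moment of order $p\in(0,1)$ decays doubly exponentially. Hölder's inequality and $\mathbb E[W_n]=1$ then give (S).

If it is persistent, Proposition 3.3 applies with $P=p_*$, because $U_n(p)\ge b^{1-p}>\frac12$ on $[1,p_*)$. This gives $\mathbb E[W_n^{p_*}]\le2$ for all $n$.

Writing $\varepsilon_n=\mathbb E[W_n^{p_*}-1-p_*(W_n-1)]$, we see that
$$
\mathbb E[\chi(W_n)]+\mathbb E[W_n^{p_*};W_n>b^2]\le C\varepsilon_n.\tag{3.4}
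$$
Thus $\varepsilon_n\to0$ implies $\mathbb E|W_n-1|^{p_*}\to0$. To prove the dichotomy, it remains to show that $\varepsilon_n\to0$ along every persistent orbit.

### 3.3 Persistent orbits come close to 1

**Lemma 3.4.** *If $U_n(p)<1-b^{1-p}$ for some $n$ and some $p\in(p_*,2]$, then $\varepsilon_k\to0$.*

*Proof.* Here $x<\frac12$, and the increasing map $U\mapsto U^2+x(1-x)$ of $[0,\infty)$ attracts $[0,1-x)$ to $x$. By (3.1) and (3.2), $\limsup_k\mathbb E[W_k^p]\le1$. Jensen's inequality concludes the proof. ∎

**Proposition 3.5.** *Every persistent orbit satisfies $\inf_n\varepsilon_n=0$.*

*Proof.* Suppose not, and write $t=1-1/b$.

**Step 1: The second moment.** We have $\inf_nU_n(p_*)>\frac12$. By Lemma 3.4, also $U_n(p)\ge1-b^{1-p}>\frac12$ on $(p_*,2]$. Proposition 3.3 with $P=2$ gives $t\le U_n(2)\le1$ for all $n$. The exact recursion $U_{n+1}(2)=U_n(2)^2+t(1-t)$ diverges from any value above $t$. Therefore
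$$
\mathbb E^*[W_n]=\mathbb E[W_n^2]=b-1\qquad\text{for all }n.
$$

**Step 2: Exponents between 2 and 3.** Let $q=p-1\in[1,2]$, so that $U_n(p)=\mathbb E^*[(W_n/b)^q]$. If $b\ge4$, Jensen's inequality gives $U_n(p)\ge t^2>\frac12$.

Now let $b=3$. For $A,B\ge0$ and $\varphi(w)=(Aw+B)^p$, the function $(\varphi(w)-\varphi(0))/w=\int_0^1\varphi'(sw)\,ds$ is convex. Jensen's inequality under $\mathbb P^*$ gives
$$
\mathbb E[\varphi(W_n)]\ge\tfrac12\varphi(0)+\tfrac12\varphi(2).
$$
Apply this to each of the six inputs of (1.1) in turn. It shows that $U_{n+1}(p)$ is at least its value for inputs uniform on $\{0,2\}$:
$$
U_{n+1}(p)\ge\tfrac9{16}\big(\tfrac49\big)^q+\tfrac6{16}\big(\tfrac89\big)^q+\tfrac1{16}\big(\tfrac43\big)^q.
$$
The right side is convex in $q$. Its derivative at $q=2$ is $\frac1{81}(9\log\frac{16}{27}+24\log\frac89)<0$. Its minimum on $[1,2]$ is therefore its value at $2$, which is $\frac{14}{27}>\frac12$.

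In both cases, Proposition 3.3 with $P=3$, applied to $(W_n)_{n\ge1}$, gives $U_n(3)\le1$ for $n\ge1$.

**Step 3: The third moment.** Expanding the cube gives
$$
R_n(3)=b^{-4}\big(3(b-1)^3+(b-1)(b-2)\big),\qquad U_{n+1}(3)-U_n(3)=R_n(3)-U_n(3)\big(1-U_n(3)\big).
$$
For $b=3$ the increment is at least $\frac{26}{81}-\frac14>0$. For $b\ge4$ we use $U_n(3)\ge t^2>\frac12$, and the increment is at least
$$
3t^3(1-t)-t^2(1-t^2)=t^2(1-t)(2t-1)>0.
$$
So $U_n(3)\to\infty$, contradicting Step 2. ∎

### 3.4 The dynamics near 1

Consider an orbit with $\varepsilon_0<\infty$. With $x=\frac12+y$ as above, put
$$
v_n(y)=U_n(p)-\tfrac12=\mathbb E^*[x^{1-X_n}]-\tfrac12\ge y,\qquad a_n=v_n'(0+)=\mathbb E^*[(1-X_n)2^{X_n}]\in[-\infty,2].
$$
Then $\varepsilon_n=2v_n(0)$, and (3.1) becomes
$$
v_{n+1}=v_n+v_n^2-y^2-\sigma_n.\tag{3.5}
$$
In particular,
$$
\varepsilon_{n+1}=\varepsilon_n+\tfrac12\varepsilon_n^2-2\sigma_n(0),\qquad a_{n+1}=(1+\varepsilon_n)a_n-\sigma_n'(0).\tag{3.6}
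$$
The first identity implies $1/\varepsilon_k\le1/\varepsilon_{k+1}+\frac12$. Comparing a sum with an integral, we obtain
$$
\sum_{k=n-\tau}^{n-1}\varepsilon_k\ge2\log(1+\tau\varepsilon_n/3)\qquad\text{if }\varepsilon_n\le1\text{ and }1\le\tau\le n.\tag{3.7}
$$

**Lemma 3.6.** *(i) If $a_n>C_0\varepsilon_n$ for some $n$, then $\varepsilon_k\to0$. (ii) Along a persistent orbit, $a_n\ge-C_0\varepsilon_n$ for all $n$.*

*Proof.* (i) By (3.6) and Lemma 3.2, $I_k=a_k-C_0\varepsilon_k$ satisfies $I_{k+1}\ge(1+\varepsilon_k)I_k$. Since $I_n>0$ and $I_k\le2$, we get $\sum_k\varepsilon_k<\infty$.

(ii) Fix $y>0$ and let $J_n=v_n'(y)+C_0(v_n(y)-y)$. By (3.5),
$$
v_{n+1}-y\le(1+2v_n)(v_n-y)-\sigma_n,\qquad v_{n+1}'\le(1+2v_n)v_n'+C_0\sigma_n.
$$
Thus $J_{n+1}\le(1+2v_n)J_n$, where $1+2v_n\ge1+2y$. The sequence $J_n$ is bounded, because $\mathbb E[W_n^{p_*}]\le2$ and $y>0$. So $J_n\ge0$ for all $n$. Now let $y\downarrow0$. ∎

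Let $\nu_n$ be the measure $2^s\,\mathbb P^*(X_n\in ds)$ restricted to $s>2$. Define
$$
Q_n(y)=\int(s-1)(1\wedge ys)^2\,\nu_n(ds),\qquad D_n(y)=v_n'(y)-a_n-yv_n''(y).
$$

**Proposition 3.7.** *There are $\eta,c_1,C_1>0$, depending only on $b$, with the following property. If $\varepsilon_n+|a_n|\le\eta$ and $0<y\le\eta$, then*
$$
\int_{s>c_1/\varepsilon_n}(s-1)\,\nu_n(ds)\ge\frac12,\qquad\frac{cy^2}{(y+\varepsilon_n)^2}\le Q_n(y)\le2,\tag{3.8}
$$
$$
|v_n'(y)-a_n|+\int(s-1)\big(1-(1+2y)^{-s}\big)\nu_n(ds)\le C\sqrt{Q_n(y)},\tag{3.9}
$$
$$
cQ_n(y)\le D_n(y)\le CQ_n(y),\qquad\Big|\log\frac{D_{n+1}(y)}{D_n(y)}-\varepsilon_n\Big|\le C_1\big(y+\varepsilon_n^2+\varepsilon_n|a_n|\big).\tag{3.10}
$$

*Proof.* We drop the index $n$. Note that $\varepsilon>0$, since $W\equiv1$ would give $a=1$.

**Step 1: Proof of (3.8).** By (3.4), the total mass of $\nu$ is at most $C\varepsilon$. The function $k(w)=(1-\log_bw)w^{p_*}\mathbb 1_{\{w\le b^2\}}$ satisfies $|k(w)-1-k'(1)(w-1)|\le C\chi(w)$. Hence
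$$
\int(s-1)\,\nu(ds)=\mathbb E[k(W)]-a=1+O(\eta),
$$
which lies in $[\frac34,2]$ for small $\eta$. The range $s\le c_1/\varepsilon$ contributes at most $Cc_1$, which is at most $\frac14$ for small $c_1$. This gives (3.8). In particular $y\le C(y+\varepsilon)\sqrt Q$.

**Step 2: Proof of (3.9) and of $D\asymp Q$.** On $\{X\le2\}$, the first three $x$-derivatives of $x^{1-X}$ are bounded uniformly for $x\in[\frac12,\frac34]$. Writing $h=v'-a$, we therefore have
$$
h(y)=\int(s-1)\big(1-(1+2y)^{-s}\big)\nu(ds)+O(y),
$$
$$
D(y)=\int(s-1)\Big[4s(s+1)\int_0^y\frac{t\,dt}{(1+2t)^{s+2}}\Big]\nu(ds)+O(y^2).
$$
Since $1-(1+2y)^{-s}\le2(1\wedge ys)$, the Cauchy–Schwarz inequality gives (3.9).

The bracket tends to $1$ as $y\to\infty$, so it is at most $1\wedge3y^2s^2$. Restricting the inner integral to $t\le y\wedge s^{-1}$ shows that the bracket is at least $c(1\wedge ys)^2$. As $y^2\le C\eta^2Q$, we obtain $D\asymp Q$ for small $\eta$.

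**Step 3: The recursion for $D$.** Differentiating (3.5) twice and using $|\sigma'''|\le C_0$ gives
$$
D_{n+1}(y)=(1+2v(y))D(y)+2a\int_0^yh(t)\,dt-4yah(y)-2yh(y)^2+O(y^2).
$$
Here $2v(y)=\varepsilon+O(y)$, and $|h(t)|\le C\sqrt{Q(y)}$ for $t\le y$. The terms after the first are therefore bounded by
$$
C\big(y|a|\sqrt Q+yQ+y^2\big)\le C\big(|a|(y+\varepsilon)+y+(y+\varepsilon)^2\big)Q.
$$
Dividing by $D\asymp Q$ gives (3.10). ∎

From now on we fix $\eta\le\frac14$ so small that, in addition, $C_1\eta\le\frac13$ and
$$
\varepsilon_n\le\eta\quad\Longrightarrow\quad\mathbb P(W_n<1/e)\le\tfrac14.\tag{3.11}
$$
This is possible by (3.4).

**Corollary 3.8.** *Suppose that $\varepsilon_k+|a_k|\le\eta$ for $j\le k<n$, and let $T=n-j\ge1$. Then*
$$
\sum_{k=j}^{n-1}\varepsilon_k\le2\log(1+T\varepsilon_j)+C+C_1\sum_{k=j}^{n-1}\varepsilon_k(\varepsilon_k+|a_k|),\tag{3.12}
$$
$$
\varepsilon_n\le C\,\frac{\log^2(T+1)}T.\tag{3.13}
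$$

*Proof.* Take $y=\eta/T$ and sum (3.10) over $k$. Since $D_n(y)\le C$ and $D_j(y)\ge c(1+T\varepsilon_j)^{-2}$, we get (3.12).

Now apply (3.12) on $[n-\tau,n)$ for $\tau\le T$, and absorb its last term using $C_1\eta\le\frac13$. Together with (3.7), this gives
$$
2\log(1+\tau\varepsilon_n/3)\le\sum_{k=n-\tau}^{n-1}\varepsilon_k\le3\log(1+\tau\varepsilon_{n-\tau})+C.
$$
So $1+T\varepsilon_{n-\tau}\ge c(T\varepsilon_n)^{2/3}$ for $T/2\le\tau\le T$. Sum over these $\tau$, divide by $T$, and use the upper bound above with $\tau=T$. We obtain $(T\varepsilon_n)^{2/3}\le C\log(T+1)$, which implies (3.13). ∎

### 3.5 Conclusion

**Proof of the dichotomy.** Consider a persistent orbit. By Lemma 3.6 we may assume that $|a_n|\le C_0\varepsilon_n$ for all $n$. Let $\eta'=\eta/(1+C_0)$, and choose $T_0$ so that the right side of (3.13) is at most $\eta'$ for $T\ge T_0$.

By Proposition 3.5 and the inequality $\varepsilon_{k+1}\le\varepsilon_k+\varepsilon_k^2/2$, there is $j$ with $\varepsilon_k\le\eta'$ for $j\le k<j+T_0$. By induction, (3.13) gives $\varepsilon_k\le\eta'$ for all $k\ge j$. It then gives $\varepsilon_n\to0$. ∎

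**Proof of the statement on fixed points.** After rescaling we may take $\kappa=1/b$. Suppose that $\pi=\mathbb P(Z>0)>0$. Then $\pi\le b\pi^2$, so $\pi\ge1/b$, and we can choose $\delta\in(0,1)$ with $2b\,\mathbb P(Z>b\delta)>\frac32$.

Put $g(t)=\mathbb P(Z>t)$. Apply Bonferroni's inequality to the $2b$ events that one input exceeds $t/\delta$ while the other input on its branch exceeds $b\delta$. For large $t$ this gives
$$
g(t)\ge2b\,\mathbb P(Z>b\delta)\,g(t/\delta)-Cg(t/\delta)^2\ge\tfrac32g(t/\delta).
$$
Hence $p_1=\sup\{p:\mathbb E[Z^p]<\infty\}$ is positive.

Suppose that $p_1\le1$. On $(0,p_1)$ we have $U=U^2+R$ with $U>0\ge R$, and so $U=\frac12(1+\sqrt{1-4R})$. By Lemma 3.1 this expression is analytic near $p_1$, which contradicts Landau's theorem. Therefore $\mathbb E[Z]<\infty$, and $\mathbb E[Z]=\mathbb E[Z]^2$ forces $\mathbb E[Z]=1$. The dichotomy now gives $Z=1$. ∎

## 4. The critical point: Proof of Theorem 2.2

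**Lemma 4.1.** *The law of $W_0(\beta)$ is increasing in $\beta$ for the convex order. For each $\beta>0$ there is $c>0$ such that, for $0<u\le c$ and $|w-1|\le c$,*
$$
\mathbb E[(W_0(\beta+u)-w)_+]-\mathbb E[(W_0(\beta)-w)_+]\ge cu.
$$

*Proof.* Let $\mathbb P_\gamma$ be the law of $\omega$ tilted by $W_0(\gamma)$. For all $u,w>0$, the left side equals
$$
\int_\beta^{\beta+u}\operatorname{Cov}_\gamma\big(\omega,\mathbb 1\{\gamma\omega>\lambda(\gamma)+\log w\}\big)\,d\gamma\ge0.
$$
This proves monotonicity. Next choose $\mathbb E[\omega]<t_1<\lambda(\beta)/\beta<t_2<\operatorname{ess\,sup}\omega$. For $(\gamma,w)$ near $(\beta,1)$, the covariance is at least $(t_2-t_1)\mathbb P_\gamma(\omega\le t_1)\mathbb P_\gamma(\omega>t_2)\ge c$. ∎

**Lemma 4.2.** *Let $m_n=\mathbb E[(\log W_n)_-]$. Then $m_{n+1}\le\log b+2m_n$. If $\varepsilon_n\le\eta$, then $m_{n+1}\le\log b+2+m_n/2$.*

*Proof.* Since $W_{n+1}\ge\max_iV_i/b$,
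$$
m_{n+1}\le\log b+\int_0^\infty\mathbb P(V_1<e^{-t})^b\,dt,\qquad\text{while}\qquad\int_0^\infty\mathbb P(V_1<e^{-t})\,dt\le2m_n.
$$
If $\varepsilon_n\le\eta$, then (3.11) gives $\mathbb P(V_1<e^{-t})^{b-1}\le\frac14$ for $t\ge2$. ∎

**Proof of Theorem 2.2.**

**Step 1: The two phases.** Under (W), Lemma 4.2 shows that $m_n$ is bounded, so $f=0$. Under (S), Jensen's inequality gives $f<0$. Moreover, (W) is equivalent to persistence. For $p<1$, the quantity $U_n(p)$ is continuous and non-increasing in $\beta$. So (W) holds exactly on $[0,\beta_c]$.

**Step 2: Higher moments.** From now on $\beta=\beta_c$. The hypotheses of Lemma 3.4 and of Lemma 3.6(i) are open conditions in $\beta$, and each excludes (S). Both must therefore fail at $\beta_c$.

Let $p>p_*$, and suppose that $\mathbb E[W_n^p]$ does not tend to infinity. Then $U_n(p)\le1$ for all $n$. For $p'\in(p_*,p\wedge2)$, uniform integrability gives $U_n(p')\to b^{1-p'}<1-b^{1-p'}$. This is the hypothesis of Lemma 3.4, a contradiction.

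Taking $p=2$ and using the exact recursion for $U_n(2)$ shows that $\mathbb E[W_0(\beta_c)^2]>b-1$. Thus $\beta_c>\beta_2$.

**Step 3: The rate.** By Step 2 and Lemma 3.6(ii), $|a_n|\le C_0\varepsilon_n$ for all $n$. Since $\varepsilon_n\to0$, Corollary 3.8 applies from some index $j$ onwards. By (3.13), $\sum_n\varepsilon_n^2<\infty$. By (3.12),
$$
\Pi_n:=\prod_{k<n}(1+\varepsilon_k)\le Cn^2.
$$
Let
$$
M_n=\int(s-1)s^2\,\nu_n(ds)=\lim_{y\downarrow0}\frac{Q_n(y)}{y^2},
$$
which is finite because $W_n$ has all moments. Iterate (3.10) from $j$ to $n$ and let $y\downarrow0$. With (3.8), this gives $c\varepsilon_n^{-2}\le M_n\le C\Pi_n$.

It follows that $\sqrt{\Pi_{n+1}}-\sqrt{\Pi_n}\ge c\varepsilon_n\sqrt{\Pi_n}\ge c$. Hence $\Pi_n\ge cn^2$, and also $\varepsilon_n\ge c/n$. Finally, $\Pi_n\asymp n^2$ gives $\sum_{n/2\le k<n}\varepsilon_k\le C$, and then (3.7) gives $\varepsilon_n\le C/n$. ∎

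For later use we record that at $\beta_c$, for $n\ge1$,
$$
\varepsilon_n\asymp1/n,\qquad|a_n|\le C/n,\qquad\Pi_n\asymp n^2,\qquad Q_n(y)\le y^2M_n\le Cy^2n^2.\tag{4.1}
$$

## 5. The free energy: Proof of Theorem 2.3

We write $W_n=W_n(\beta_c)$, $\overline W_n=W_n(\beta_c+u)$ and $L=|\log u|$. Bars denote quantities attached to the second orbit. By Lemma 4.1, $W_n\preceq\overline W_n$.

### 5.1 The upper bound on $|f|$

Put $\rho_n=\bar\sigma_n-\sigma_n=R_n-\overline R_n$.

**Lemma 5.1.** *For small $u$, we have $\rho_n(0)\ge0$ and $|\rho_n'(0)|\le C(L\rho_n(0)+u^2)$.*

*Proof.* Replace the $V_i$ by the $\overline V_i$ one at a time. For concave $\varphi$, one replacement contributes
$$
\mathbb E[\varphi(V)]-\mathbb E[\varphi(\overline V)]=\int_0^\infty(-\varphi''(w))\big(\mathbb E[(\overline V-w)_+]-\mathbb E[(V-w)_+]\big)\,dw.
$$
In our case $\varphi(w)=(w+B)^p-w^p$ with $B\ge0$, and
$$
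-\varphi''(w)=p(p-1)(2-p)\int_w^{w+B}t^{p-3}\,dt.
$$
Hence there is a positive measure $\pi_n$, not depending on $p$, such that
$$
R_n(p)-\overline R_n(p)=b^{1-2p}p(p-1)(2-p)\int t^p\,\pi_n(dt),\qquad1<p<2.
$$
Fix $\delta>0$ with $p_*\pm\delta\in(1,2)$. By Lemma 3.1, $\int t^{p_*\pm\delta}\,\pi_n(dt)\le C$. Splitting the integral at $|\log t|=4L/\delta$ gives
$$
\int t^{p_*}|\log t|\,\pi_n(dt)\le CL\int t^{p_*}\,\pi_n(dt)+Cu^2,
$$
and the claim follows. ∎

Let $e_n=\bar\varepsilon_n-\varepsilon_n\ge0$ and $\alpha_n=a_n-\bar a_n$. Smoothness in $\beta$ gives $e_0+|\alpha_0|\le Cu$. By (3.6),
$$
e_{n+1}\le(1+\bar\varepsilon_n)e_n-2\rho_n(0),\qquad\alpha_{n+1}=(1+\bar\varepsilon_n)\alpha_n-e_na_n+\rho_n'(0).
$$
The first relation gives $e_n\le Cu\overline\Pi_n$ and $\sum_n\rho_n(0)/\overline\Pi_{n+1}\le Cu$. Insert these bounds in the second relation, and use (4.1) and Lemma 5.1. We obtain
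$$
|\alpha_n|\le CLu\,\overline\Pi_n\qquad\text{for }n\le1/u.\tag{5.1}
$$

Fix $j\ge1$ such that $\varepsilon_k+|a_k|\le\eta/4$ for all $k\ge j$. Fix $T_0$ such that the right side of (3.13) is at most $\eta/2$ for $T\ge T_0$. Let $N$ be the first $n\ge j$ with $|\alpha_n|>L^{-3}$ or $n\ge u^{-1/2}$.

For small $u$, we have $|\bar a_k|\le\eta/2$ for $j\le k<N$. By continuity in $\beta$, also $\bar\varepsilon_k\le\eta/2$ for $j\le k\le j+T_0$. Induction with (3.13) then gives
$$
\bar\varepsilon_n\le\min\big\{\eta/2,\ C\log^2(n+1)/n\big\}\qquad\text{for }j\le n\le N.
$$
Since $|\bar a_k|\le C/k+L^{-3}$ and $\sum_{k<N}\bar\varepsilon_k\le CL^3$, the last sum in (3.12) is bounded. Hence $\overline\Pi_N\le CN^2$.

By (5.1) and the definition of $N$, we get $N\ge cu^{-1/2}L^{-2}$. Lemma 4.2 gives $\bar m_N\le C$. By (1.2), $|f(\beta_c+u)|\le C2^{-N}$, which is the upper bound in Theorem 2.3. ∎

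### 5.2 Tail bounds before the onset of strong disorder

In this subsection $(W_n)$ is an arbitrary orbit. Call it *alive at time $T$* if $U_T(\frac12)\ge\frac12$. Since $U_{n+1}(\frac12)\le U_n(\frac12)^2$, it is then alive at all earlier times. So is every orbit below it in the convex order.

If a polymer orbit is not alive at time $T$, then $\mathbb E[\sqrt{W_{T+i}}]\le2^{-2^i}$ for all $i$. By Jensen's inequality,
$$
|f|\ge2^{-T}.\tag{5.2}
$$

**Lemma 5.2.** *If the orbit is alive at time $n+k$, then $\mathbb P^*(X_n>k)\le C2^{-k}$.*

*Proof.* We may take $n=0$ and $q=\mathbb P^*(X_0>k)>0$. Let $\mathcal A$ be the event that some edge of the graph of generation $j$ has weight larger than $b^k$. Then
$$
\mathbb P(\mathcal A)\le2^jq\,b^{j-k},\qquad\mathbb E[W_j;\mathcal A^c]\le(1-q)^{2^j}.
$$
By the Cauchy–Schwarz inequality, for $j\le k$,
$$
\frac1{2\sqrt b}\le\mathbb E[\sqrt{W_j}]\le(2^jq\,b^{j-k})^{1/2}+e^{-2^jq/2}.
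$$
Let $A=\log(16b)$, and take the least $j$ with $2^jq\ge A$, so that $2^jq\le2A$. Either $j>k$, or the display gives $j\ge k-C$. In both cases $q\le C2^{-k}$. ∎

The next lemma improves this bound on average over a dyadic window.

**Lemma 5.3.** *There is $k_0=k_0(b)$ with the following property. If $k\ge k_0$ is a power of $2$ and the orbit is alive at some time $T\ge k\log^2k$, then*
$$
\mathbb E^*[2^{X_0\wedge2k};X_0>k]\le32/k.
$$

*Proof.* **Step 1: Comparison with the Derrida–Retaux recursion.** Let $q=\mathbb P^*(X_0>k)\le C2^{-k}$. On $\{X_0\le k\}$, replace $W_0$ by its conditional mean on that event. This lowers $W_0$ in the convex order and does not change the quantity to be bounded.

After this change, $W_j\ge\gamma_j:=(1-q)^{2^j}$ almost surely. For large $k_0$ we have $\gamma_j\ge1/b$ whenever $j\le k/2$. The size-biased variables satisfy
$$
W_{j+1}^*\overset d=\frac1b\big(W_j^*\widetilde W_j^*+V_2+\dots+V_b\big),
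$$
where all variables on the right are independent and a tilde denotes an independent copy.

Let $Y_0=(X_0\wedge2k)\mathbb 1_{\{X_0>k\}}$ under $\mathbb P^*$, and let $Y_{j+1}=(Y_j+\widetilde Y_j-1)_+$. By induction, $W_j^*$ stochastically dominates $\gamma_jb^{Y_j}$. Lemma 5.2 therefore gives
$$
\mathbb E[2^{Y_j\wedge m}]\le Cm\qquad\text{for }j\le k/2\text{ and }1\le m\le T-j.\tag{5.3}
$$

**Step 2: Merging large values.** Let $N_j$ be the number of non-zero values among the $2^j$ copies of $Y_0$ from which $Y_j$ is built. Then $\mathbb P(N_j=0)=\gamma_j$ and $Y_j\le2kN_j$. Moreover, $Y_j>k-j$ when $N_j\ge1$.

For $i\ge1$, put $g_j(i)=\mathbb E[2^{Y_j};N_j=i]/\gamma_j$. For $j<k$ the positive part in the recursion has no effect on $\{N_{j+1}\ge1\}$, so
$$
g_{j+1}(i)=g_j(i)+\frac12\sum_{l=1}^{i-1}g_j(l)g_j(i-l).
$$
In particular, $g_{j+\tau}(2i)\ge\tau g_j(i)^2/2$ as long as $j+\tau\le k$.

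Suppose that the lemma fails, so that $g_0(1)\ge32/k$. For $2^r\le k/4$, set
$$
\tau_r=k2^{-r-2},\qquad j_r=\tau_0+\dots+\tau_{r-1}\le k/2,\qquad B_r=\tfrac14\tau_r\,g_{j_r}(2^r).
$$
Then $B_0\ge2$ and $B_{r+1}\ge B_r^2$.

Choose $J=2^r\in[3\log_2k,\,6\log_2k]$. Then $B_r\ge2^J\ge k^3$, so $g_{j_r}(J)\ge16k^2J$ and
$$
\mathbb E[2^{Y_{j_r}\wedge2kJ}]\ge16k^2J/b.
$$
For large $k_0$, this contradicts (5.3) with $m=2kJ$. ∎

### 5.3 Growth of the perturbation

We return to the orbits $W_n\preceq\overline W_n$. For measurable $G\ge0$, define
$$
\Delta_n(w)=\mathbb E[(\overline W_n-w)_+]-\mathbb E[(W_n-w)_+]\ge0,\qquad\langle G\rangle_n=\int_0^\infty\frac{G(w)}{w^2}\,\Delta_n(w)\,dw,
$$
$$
\mathcal T_nG(w)=2b\,\mathbb E\big[(\theta G)(wW_n/b)\big],\qquad\theta(w)=\frac w{1+w}.
$$
The operators $\mathcal T_n$ are linear and monotone, and do not depend on $u$. Let $\mathcal G$ be the class of non-negative convex functions on $[0,\infty)$ that vanish at $0$ and grow at most polynomially.

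**Lemma 5.4.** *If $G\in\mathcal G$, then $\mathcal T_nG\in\mathcal G$ and $\langle G\rangle_{n+1}\ge\langle\mathcal T_nG\rangle_n$.*

*Proof.* Since $G'(w)\ge G(w)/w$, we have $2\theta'G'+\theta''G\ge0$. So $\theta G$ is convex, which proves the first claim.

For the second claim, replace the $2b$ inputs of (1.1) one at a time. As a function of the current input $w$, the output is $Aw+B$. Here $A$ has the law of $W_n/b$ or of $\overline W_n/b$, and $B\ge0$ is independent of $A$ with $\mathbb E[B]\le1$. This replacement contributes $\mathbb E[A\,\Delta_n((t-B)/A)]$ to $\Delta_{n+1}(t)$, and $\Delta_n$ vanishes on $(-\infty,0]$. Its contribution to $\langle G\rangle_{n+1}$ is therefore
$$
\int_0^\infty\mathbb E\Big[\frac{A^2G(Aw+B)}{(Aw+B)^2}\Big]\Delta_n(w)\,dw.
$$
The function $G(w)/w$ is non-decreasing, and $\mathbb E[(Aw+B)^{-1}\mid A]\ge(Aw+1)^{-1}$. So the expectation in the integrand is at least $w^{-2}\mathbb E[(\theta G)(Aw)]$. By convexity of $\theta G$, this is at least $w^{-2}\mathbb E[(\theta G)(wW_n/b)]$. Summing over the $2b$ replacements completes the proof. ∎

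**Proposition 5.5.** *There is $c>0$ such that, for all small $u$, all large $N$ and all $K\in[N\log^4N,\,2N\log^4N]$,*
$$
\int_0^\infty(t\wedge K)\,2^{t\wedge K}\,\mathbb P^*(\overline X_N>t)\,dt\ge cuN^2.
$$

*Proof.* Let $y=1/(N\log^3N)$, and let $p<p_*$ be the corresponding exponent. For a constant $t_0\ge e^2$ to be chosen, put
$$
\psi(t)=\mathbb 1_{\{t\ge t_0\}}\int_{t_0}^t\Big(1-\frac1{\log s}\Big)ds,\qquad G(w)=w^p\,\psi(\log_bw).
$$
The function $\psi$ is convex, and $\frac12(t-t_0)_+\le\psi(t)\le t_+$. Also $G\in\mathcal G$.

**Step 1: $G$ is a subsolution.** We claim that there are $t_0$ and $n_0$ such that, for large $N$,
$$
\mathcal T_nG\ge(1+\varepsilon_n)\big(1-C(n^{-2}+y)\big)G\qquad\text{for }n_0\le n<N.\tag{5.4}
$$
Let $\widehat{\mathbb E}$ be the expectation tilted by $W_n^p$, and let $\xi=X_n-1$. Then
$$
\mathcal T_nG(b^t)=(1+2v_n(y))\,b^{pt}\,\widehat{\mathbb E}\big[\theta(b^{t+\xi})\psi(t+\xi)\big].
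$$
We have $1\le\mathbb E[W_n^p]\le2$ and $\widehat{\mathbb E}[\xi]=-v_n'(y)/\mathbb E[W_n^p]$. By (3.8), (3.9) and (4.1), there is $c_2\in(0,1)$ such that, for $n_0$ and $N$ large,
$$
2v_n(y)\ge\varepsilon_n-Cy,\qquad|\widehat{\mathbb E}[\xi]|\le C(n^{-1}+yn),\qquad\widehat{\mathbb E}[\xi;\,\xi\ge2c_2n]\ge\tfrac18.
$$

It suffices to consider $t>t_0$. The quantity $\psi(t+\xi)-\psi(t)-\psi'(t)\xi$ is non-negative. If $\xi\ge2t$, it is at least
$$
(\xi-t)\big(\psi'(2t)-\psi'(t)\big)\ge\frac{c\,\xi}{\log^2t}.
$$
Furthermore, $(1-\theta(b^s))\psi(s)\le Cb^{-s/2}$ and $\widehat{\mathbb E}[b^{-\xi/2}]\le\sqrt b$. Altogether, with constants independent of $t_0$,
$$
\widehat{\mathbb E}\big[\theta(b^{t+\xi})\psi(t+\xi)\big]\ge\psi(t)+\frac{c\,\mathbb 1_{\{t\le c_2n\}}}{\log^2t}-Cb^{-t/2}-C(n^{-1}+yn).
$$
Choose $t_0$ so that $Cb^{-t/2}\le c/(2\log^2t)$ for all $t\ge t_0$. Then take $n_0$ large.

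- If $t\le c_2n$, the right side is at least $\psi(t)$, because $n^{-1}+yn\le C/\log^3n$.
- If $t>c_2n$, then $\psi(t)\ge cn$ and $b^{-t/2}\le C/n$. The right side is at least $(1-C(n^{-2}+y))\psi(t)$.

This proves (5.4).

**Step 2: Iteration.** Define the positive linear functional $\Lambda(F)=\langle\mathcal T_0\cdots\mathcal T_{N-1}F\rangle_0$. Let $G_0(w)=w\,\psi(\log_bw)\le G(w)$. By (5.4) and $\Pi_N\ge cN^2$,
$$
\Lambda(G)\ge cN^2\,\langle\mathcal T_0\cdots\mathcal T_{n_0-1}G_0\rangle_0.
$$
The function $\mathcal T_0\cdots\mathcal T_{n_0-1}G_0$ is non-decreasing and does not depend on $N$ or $u$.

We always have $\operatorname{ess\,sup}W_n\ge1$, and (3.8) gives $\operatorname{ess\,sup}W_n\ge b^{cn}$ for large $n$. Increasing $n_0$ if necessary, we get $\prod_{n<n_0}(\operatorname{ess\,sup}W_n/b)>2b^{t_0}$. The function above is then positive at $w=\frac12$. Lemma 4.1 now gives $\Lambda(G)\ge cuN^2$.

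**Step 3: Truncation.** Let $F(w)=w^{p_*}$. Since $\mathcal T_nF\le(1+\varepsilon_n)F$,
$$
\Lambda(F)\le\Pi_N\langle F\rangle_0=\frac{\Pi_N\,e_0}{p_*(p_*-1)}\le CuN^2.
$$
Let $G_K\in\mathcal G$ agree with $G$ on $[0,b^K]$ and continue along the tangent beyond $b^K$. For $w=b^t$ we have $w^p=(1+2y)^{-t}F(w)$. Since $yK\ge\log N$,
$$
0\le G-G_K\le K(1+2y)^{-K}F\le KN^{-3/2}F.
$$
Hence $\Lambda(G_K)\ge cuN^2$ for large $N$. By Lemma 5.4, $\langle G_K\rangle_N\ge cuN^2$.

Finally, $G_K$ vanishes on $[0,1]$, and for $t\ge0$,
$$
\frac{G_K(b^t)}{b^t}\le C(t\wedge K)2^{t\wedge K},\qquad\Delta_N(b^t)\le\mathbb P^*(\overline X_N>t).
$$
Substituting $w=b^t$ in the definition of $\langle G_K\rangle_N$ proves the proposition. ∎

### 5.4 The lower bound on $|f|$

Take $N=\lceil u^{-1/2}L\rceil$, a power of two $K\in[N\log^4N,\,2N\log^4N]$, and
$$
T=N+\lceil8K\log^2(8K)\rceil\le Cu^{-1/2}L^7.
$$
Suppose that $(\overline W_n)$ is alive at time $T$, and write $q(t)=\mathbb P^*(\overline X_N>t)$.

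Apply Lemma 5.3 to the orbit started from $\overline W_N$. It gives $\int_k^{2k}2^tq(t)\,dt\le C/k$ for every power of two $k\in[k_0,4K]$. Summing over $k$,
$$
\int_0^{8K}t\,2^tq(t)\,dt\le C\log K.
$$

For the remaining range, Lemma 5.2 gives $q(8K)\le C2^{-8K}$. Also $q(t)\le b^{-t}\mathbb E[\overline W_N^2]\le b^{C2^N-t}$, because $\mathbb E[\overline W_{n+1}^2]\le\mathbb E[\overline W_n^2]^2$. Together with $q\le1$, this gives
$$
K2^K\int_{8K}^\infty q(t)\,dt\le K2^K\sqrt{q(8K)}\int_0^\infty\sqrt{q(t)}\,dt\le CK2^{N-3K}\le C.
$$

Proposition 5.5 now yields $L^2\le uN^2\le C\log K\le CL$, which is false for small $u$. So the orbit is not alive at time $T$, and (5.2) gives $|f(\beta_c+u)|\ge2^{-T}$. This completes the proof of Theorem 2.3. ∎
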